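\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[paper=a4paper,margin=2.8cm]{geometry}
\usepackage[utf8]{inputenc}

\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bfk}{\mathbf{k}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\inv}{^{-1}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.--} }
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
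\numberwithin{equation}{section}

\title[Orbit closures on real projective surfaces]{Orbit closures for automorphism groups of real projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the closures of real orbits for every non-elementary group of automorphisms of a real K3 or Enriques surface. Off the maximal invariant curve, an orbit is either finite or dense in a union of connected components. The group need not contain parabolic elements, and no expansion is assumed. The main step is a study of invariant sets near the points at which the group accumulates the identity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Orbit closures}
Let $X$ be a smooth projective surface defined over $\R$, with $X(\R)\neq\emptyset$, and let $\Gamma$ be a group of real automorphisms of $X$. The group $\Gamma$ is \textbf{non-elementary} if its action on $H^2(X(\C);\Z)$ contains a non-Abelian free group. In that case only finitely many irreducible curves of $X(\C)$ are $\Gamma$-periodic. Their union $D_\Gamma$, which may be empty, is the \textbf{maximal invariant curve} (see \cite[\S 3]{finite}).

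The first of the five problems listed by Cantat and Dujardin in \cite[\S 1.1]{survey} is to describe the orbit closures of such a group. We solve it on $X(\R)$ under the following two conditions.
\begin{enumerate}
\item[(A)] $\Gamma$ preserves a positive, real analytic area density on $X(\R)$.
\item[(F)] $X$ and $\Gamma$ are defined over a finitely generated subfield of $\C$.
\end{enumerate}
Condition (F) holds whenever $\Gamma$ is finitely generated. \emph{On a K3 or Enriques surface both conditions hold for every $\Gamma$}: the area comes from a trivialization of $K_X^{\otimes 2}$ (see \cite[\S 1.3]{survey}), and $\Aut(X_\C)$ is finitely generated \cite{namikawa,sterk}.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a non-elementary group of automorphisms of a real projective surface $X$, satisfying (A) and (F). Let $U$ be a connected component of $X(\R)\setminus D_\Gamma$ and let $x\in U$. Then either $\Gamma\cdot x$ is finite, or
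\[ \overline{\Gamma\cdot x}=\overline{\Gamma\cdot U}. \]
\end{thm}

Thus, if there is no invariant curve and $X(\R)$ is connected, every real orbit is finite or dense.

\begin{cor}\label{cor:closed}
With the same notation, a closed $\Gamma$-invariant subset of $X(\R)$ either contains $U$, or meets $U$ in at most countably many points, all with finite orbits. In particular, every invariant Cantor set, and every invariant continuum which has empty interior and is not a point, is contained in $D_\Gamma$.
\end{cor}

There is also a consequence in the spirit of Mazur's conjecture on the topology of rational points \cite{mazur}. It does not require a genus $1$ fibration.

\begin{cor}\label{cor:mazur}
Let $X$ be a K3 or Enriques surface over a number field $\bfk\subset\R$, and assume that $\Gamma=\Aut(X_\bfk)$ is non-elementary. Then, for each component $U$ of $X(\R)\setminus D_\Gamma$, the set $X(\bfk)\cap U$ is finite or dense in $U$.
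\end{cor}

\subsection{Earlier work}
For linear actions on tori, the alternative ``finite or dense'' is due to Guivarc'h and Starkov \cite{guivarch-starkov} and to Muchnik \cite{muchnik}. Benoist and Quint \cite{benoist-quint} obtained it, on a large class of homogeneous spaces, from a classification of stationary measures. Brown and Rodriguez Hertz \cite{br} classified the \emph{hyperbolic} stationary measures of area preserving actions on surfaces, and Chung \cite{chung} deduced a description of orbit closures for \emph{uniformly expanding} actions. See \cite{benard-zhang} for recent progress, again under expansion hypotheses.

On non-rational surfaces, Cantat and Dujardin describe all real and complex orbit closures in \cite[Thm 10.1]{hyperbolic} under three assumptions: $\Gamma$ contains a parabolic element, it has no invariant curve, and each of its finite orbits is uniformly expanding. Partial results under the first assumption alone are in \cite[\S 8]{invariant}; completing them is posed as a problem in \cite[\S 1.9]{survey}. Without parabolic elements, Roda \cite{roda} classified the hyperbolic stationary measures, building on \cite{stiffness,befr}.

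Two phenomena escape these methods. One is a diffuse invariant measure with vanishing Lyapunov exponents (see \cite[\S 2]{survey}), which could be carried by a Cantor set. The other is a finite orbit which is not expanding, around which other orbits could be trapped. Theorem~\ref{thm:main} removes the three assumptions above for real orbits. It applies, for instance, to every Schottky subgroup of the automorphism group of a real Wehler surface. We do not treat complex orbits, and we do not prove equidistribution.

\medskip

\noindent\textbf{Notes on the proof.--} Both phenomena force the group to contain non-commuting elements that converge to the identity on an open set (Section~\ref{sec:exponents}). Our main task is to show that the boundary of an orbit closure $K$ cannot enter such an open set outside $D_\Gamma$ (Section~\ref{sec:local}). Once this is known, the results of \cite{br,stiffness} apply (Section~\ref{sec:conclusion}).

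An element which is $\e$-close to the identity coincides with a flow up to an error $e^{-c/\e}$. Near a point where a disk touches $K$, the set $K$ is therefore bounded by a flow line, with exponential accuracy. We show that a second small element acts on this line almost as a translation, since otherwise $K$ would be bounded by an invariant analytic arc. In thinner coordinates the commutators are then exponentially closer to the identity, and the argument can be repeated. After $j$ repetitions the word length is $O(4^j)$, while the accuracy is a tower of $j$ exponentials. This contradicts an effective \L ojasiewicz inequality (Section~\ref{sec:schottky}), in which the number of exponentials is bounded.

The convergence of iterated commutators goes back to Zassenhaus, and to Ghys \cite{ghys} for analytic maps. The idea of magnifying small elements by an expanding one comes from Nakai \cite{nakai} and Loray and Rebelo \cite{loray-rebelo}. In dimension $2$, commutators were used to produce recurrent orbits in \cite{rebelo-reis}, on Markov surfaces in \cite{rebelo-roeder}, and on K3 surfaces in \cite{filip-tosatti}.

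\medskip

\noindent\textbf{Notation.--} We write $\Sigma=X(\R)$ and $D=D_\Gamma$. The letters $c$ and $C$ denote positive constants which may change from line to line. We embed $X(\C)$ in some $\P^m(\C)$, viewed as the set of Hermitian projectors of rank one, and $\dist$ is the induced Euclidean distance.

\section{A Schottky subgroup and its fixed points}\label{sec:schottky}

\subsection{Construction}
Call a divisor, or a class in $\NS(X_\C;\R)$, \textbf{positive} if it is the sum of an ample one and of an effective one supported on $D$. Positive classes form an open convex cone, which is stable under the addition of nef classes.

\begin{lem}\label{lem:schottky}
There are a positive divisor $H$ and elements $a,b\in\Gamma$, generating a non-elementary group, such that $s^*H+t^*H-4H$ is positive for all $s\neq t$ in $S=\set{a,a\inv,b,b\inv}$.
\end{lem}

\begin{proof}
By \cite[\S 3]{finite}, $\Gamma$ contains a loxodromic element $f$ whose periodic curves are exactly the components of $D$. There are non-zero isotropic nef classes $\theta^\pm$ and $\lambda>1$ with $f^*\theta^\pm=\lambda^{\pm1}\theta^\pm$. An irreducible curve is $f$-periodic if and only if it is orthogonal to $\theta^+$, if and only if it is orthogonal to $\theta^-$ (see \cite{cantat,kawaguchi}).

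As $\Gamma$ is non-elementary, $f$ has a conjugate $f'$ such that the four classes $\theta_1,\dots,\theta_4$ attached to $f$ and $f'$ are pairwise non-proportional. Number the maps $f^{\pm1}$, $f'^{\pm1}$ so that $f_i^*\theta_i=\lambda\theta_i$.

For $i\neq j$, the class $\alpha=\theta_i+\theta_j$ is nef and big, and the curves orthogonal to it are those of $D$. By the Hodge index theorem, the intersection matrix of $D$ is negative definite. So some effective divisor $E$ supported on $D$ has negative intersection with each component of $D$. Write $\alpha$ as ample plus effective. Then one sees that, for small $t>0$, the class $\alpha-tE$ has positive square and positive degree on every curve. It is ample by \cite[Thm 2.3.18]{lazarsfeld}, so $\alpha$ is positive.

Set $\Theta=\sum_i\theta_i$. Then $(f_i^n)^*\Theta+(f_j^n)^*\Theta-4\Theta$ is the sum of $\lambda^n(\theta_i+\theta_j)-4\Theta$ and of a nef class, so it is positive for large $n$. Take $a=f^n$, $b=f'^n$, and for $H$ a multiple of a rational class close to $\Theta$.
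\end{proof}

From now on $G=\langle a,b\rangle$, and lengths are word lengths with respect to $S$. The height inequality in the next proof is of the kind used by Silverman and Kawaguchi \cite{silverman,kawaguchi}.

\begin{lem}\label{lem:fixed}
\begin{enumerate}
\item A non-trivial reduced word in $a$, $b$ preserves no irreducible curve outside $D$. Hence $G$ is free on $a$, $b$, and each $w\in G\setminus\set{\id}$ has finitely many fixed points in $X(\C)\setminus D$.
\item Let $\bfk\subset\C$ be a finitely generated field of definition of $X$ and $G$. Only finitely many points of $X(\bfk)\setminus D$ have a finite $G$-orbit, and there is an $M$ such that each $w\in G\setminus\set{\id}$ fixes at most $M$ points of $X(\bfk)\setminus D$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varphi$ be a real function on a set on which $a$ and $b$ act, and assume that
\begin{equation}\label{eq:convex}
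\varphi(sy)+\varphi(ty)\geq 4\varphi(y)-2B\qquad\text{for all $y$ and all $s\neq t$ in $S$.}
\end{equation}
If $y$ is fixed by a non-trivial cyclically reduced word, this word traces a cycle without backtracking through $y$. Applying \eqref{eq:convex} at a point of the cycle where $\varphi$ is maximal, we get $\varphi(y)\leq B$.

For (1), take $\varphi(Z)=H\cdot Z>0$ on the set of irreducible curves $Z\not\subset D$, and $B=0$.

For (2), enlarge $\bfk$ so that all the divisors of Lemma~\ref{lem:schottky} are defined over it. Moriwaki \cite{moriwaki} constructs height functions $h_L$ on $X(\bfk)$ which are additive and functorial in $L$ up to bounded terms, and bounded below off the base locus of $L$. When $L$ is ample, they have finite sublevel sets. So $\varphi=h_H$ satisfies \eqref{eq:convex} on $X(\bfk)\setminus D$ for some $B$, and $\set{\varphi\leq B}$ is a finite subset of $X(\bfk)\setminus D$. To conclude, note that a point with finite orbit is fixed by a power of $a$, and that every word is conjugate to a cyclically reduced one.
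\end{proof}

\subsection{An effective \L ojasiewicz inequality}
We use the following theorem of Jeronimo, Perrucci and Tsigaridas \cite[Thm 1]{jpt}. \emph{Let $Z\subset\R^n$ be a compact set defined by $p$ polynomial equations and non-strict inequalities, and let $P$ be a polynomial which is positive on $Z$. Assume that all these polynomials have degree at most an even integer $d$, and integer coefficients bounded by $A\geq 2n+2p$. Then}
\begin{equation}\label{eq:jpt}
\min_Z P\geq (16Ad^n)^{-n2^nd^n}.
\end{equation}

\begin{pro}\label{pro:loja}
Let $Y\subset X(\C)\setminus D$ be compact. There is a constant $C_0$ with the following property. Let $w\in G\setminus\set{\id}$ have length at most $\ell$, and let $0<\rho\leq1/2$. Then any set of at least $e^{C_0\ell}$ points of $Y$ at mutual distance $\geq\rho$ contains a point $y$ such that
\[ \dist(wy,y)\geq\rho^{T(\ell)},\qquad\text{where }\ T(\ell)=\exp(\exp(C_0\ell)). \]
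\end{pro}

No arithmetic assumption is made on $X$. This is possible because Lemma~\ref{lem:fixed}(1) is stable under deformation.

\begin{proof}
Spread out $X\subset\P^m$, $D$, $a$, $b$, and the ample and effective divisors occurring in Lemma~\ref{lem:schottky}, over an affine $\Q$-variety $\mathcal T$. Thus $X=X_{t_0}$ for some $t_0\in\mathcal T(\C)$. After removing a hypersurface of $\mathcal T$ defined over $\Q$, the following holds for \emph{every} $t\in\mathcal T(\C)$: the fiber $X_t$ is a smooth surface, $a_t$ and $b_t$ are automorphisms preserving the curve $D_t$, and the positivity properties of Lemma~\ref{lem:schottky} are satisfied. By the proof of Lemma~\ref{lem:fixed}(1), $w_t$ has finitely many fixed points outside $D_t$.

Take real and imaginary parts as coordinates. The family $(X_t)$, the family $(D_t)$ and the graphs of the generators become real algebraic sets defined over $\Q$. Choose a compact set $\mathcal Y\subset\set{(t,y)\,;\ y\in X_t\setminus D_t}$ which contains $\set{t_0}\times Y$ and is defined by equations and non-strict inequalities over $\Q$. For instance, restrict $t$ to a ball, and bound from below the sum of the squares of the equations of $D_t$.

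We may assume that $w=s_\ell\cdots s_1$ has length $\ell$. A fixed point of $w_t$ is a solution of the system $y^j=(s_j)_t(y^{j-1})$, $y^\ell=y^0$, which has bounded degree and $O(\ell)$ variables. By Milnor's bound on the number of connected components \cite{milnor}, $w_t$ has fewer than $q=\lceil e^{C\ell}\rceil$ fixed points outside $D_t$.

Let $Z$ be the set of tuples $(t,(y_i^j))$, with $1\leq i\leq q$ and $0\leq j\leq\ell$, such that
\[ (t,y_i^0)\in\mathcal Y,\qquad y_i^j=(s_j)_t(y_i^{j-1}),\qquad \lceil\rho\inv\rceil^2\,|y_i^0-y_{i'}^0|^2\geq1\quad(i\neq i'). \]
It is compact, and $P=\sum_i|y_i^\ell-y_i^0|^2$ is positive on it. Here $n$ and $p$ are at most $e^{C\ell}$, the degrees are bounded, and the coefficients are $O(\rho^{-2})$. So \eqref{eq:jpt} gives $P\geq\rho^{\exp(\exp(C\ell))}$ on $Z$. It remains to take $t=t_0$.
\end{proof}

\subsection{Invariant arcs}

\begin{lem}\label{lem:arc}
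Let $g,h\in G$ be two elements that do not commute. There is no real analytic arc $I\subset\Sigma\setminus D$ which shares a non-trivial subarc with $g(I)$ and a non-trivial subarc with $h(I)$.
\end{lem}

\begin{proof}
The germs of smooth complex curves in $X(\C)$ form a (disconnected) Riemann surface. Let $\mathcal S$ be the component containing the complexification of $I$. It is preserved by $g$, $h$ and the complex conjugation. The fixed points of the conjugation form a real curve in $\mathcal S$. Its component $I'$ containing $I$ is preserved by $g$ and $h$.

If $\mathcal S$ is compact, its image is a $g$-invariant curve outside $D$, contradicting Lemma~\ref{lem:fixed}. If $\mathcal S$ is $\C$ or $\C^\times$, its automorphism group is metabelian. Otherwise $\mathcal S$ is hyperbolic, and $\langle g,h\rangle$ acts on $I'$ by isometries of the Poincar\'e metric, hence through a metabelian group. Since $\langle g,h\rangle$ is free of rank $2$, in the last two cases one of its non-trivial elements fixes $I$ pointwise. This again contradicts Lemma~\ref{lem:fixed}.
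\end{proof}

\section{Vanishing exponents and local non-discreteness}\label{sec:exponents}

\begin{defi}
The \textbf{non-discreteness locus} $\cN$ is the set of points $y\in\Sigma$ for which there exist pairs $(\alpha_n,\beta_n)$ of non-commuting elements of $G$ that converge uniformly to the identity on a neighborhood of $y$ in $X(\C)$. It is an open subset of $\Sigma$.
\end{defi}

If $g,h\in G$ do not commute, they freely generate a free group. Hence the two commutators
\begin{equation}\label{eq:comm}
g'=[g,h],\qquad h'=[g,h\inv]
\end{equation}
do not commute either. Suppose that $g^{\pm1}$ and $h^{\pm1}$ are $\delta$-close to the identity on a ball of $\C^2$ of radius $r\leq1$. By the Cauchy estimates, $g'^{\pm1}$ and $h'^{\pm1}$ are $C\delta^2/t$-close to the identity on the ball of radius $r-4\delta-t$. So there is a $\delta_0>0$ such that, for $r=1$ and $\delta\leq\delta_0$, the iteration of \eqref{eq:comm} converges to the identity on the ball of radius $1/2$ (see \cite{ghys,loray-rebelo}).

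Let $\nu$ be the uniform measure on $S$; note that it is symmetric. For $\omega=(f_j)\in S^{\mathbf N}$, set $f_\omega^n=f_{n-1}\cdots f_0$. By Condition (A), the Lyapunov exponents of an ergodic $\nu$-stationary measure on $\Sigma$ are opposite to each other. The measure is \textbf{hyperbolic} if they do not vanish.

\begin{pro}\label{pro:pigeon}
If an ergodic $\nu$-stationary measure $\mu$ on $\Sigma$ is not hyperbolic, then $\supp(\mu)$ meets $\cN$.
\end{pro}

\begin{proof}
Let $\gamma=10^{-3}$. By the Oseledets theorem, there are $y\in\supp(\mu)$ and $C>0$ such that, with probability at least $1/2$, the differentials $P_j=D_yf_\omega^j$ satisfy $\|P_j^{\pm1}\|\leq Ce^{\gamma j}$ for all $j$.

Fix such an $\omega$ and a large $n$, and set $r=e^{-4\gamma n}$. In a fixed finite atlas of real holomorphic charts, write $f_\omega^j(y+\xi)=f_\omega^j(y)+P_j\xi_j$. Then $\xi_{j+1}=\xi_j+O(e^{3\gamma j}|\xi_j|^2)$. By induction,
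\begin{equation}\label{eq:linear}
f_\omega^n(y+\xi)=f_\omega^n(y)+P_n\big(\xi+O(e^{-\gamma n}r)\big)\qquad(\xi\in\C^2,\ |\xi|\leq r).
\end{equation}

Each element of $G$ has mass at most $(\sqrt3/2)^n$ for $\nu^{*n}$. So \eqref{eq:linear} holds for at least $\frac12(2/\sqrt3)^n$ distinct elements. Sort them according to the chart used at $f_\omega^n(y)$, and according to the six real coordinates of $(f_\omega^n(y),P_n)$ up to an error $e^{-6\gamma n}$. There are $O(e^{40\gamma n})$ classes, so one of them has at least $e^{n/10}$ elements.

If $u$ and $v$ belong to this class, \eqref{eq:linear} shows that $v\inv u$ and its inverse are $o(r)$-close to the identity on the ball of center $y$ and radius $r/2$. Fix $v$. The elements $v\inv u$ have length at most $2n$, and a cyclic subgroup of $G$ contains at most $4n+1$ such elements. Hence two of them do not commute. Rescaling the ball and iterating \eqref{eq:comm}, we get $y\in\cN$.
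\end{proof}

\section{Invariant sets in the non-discreteness locus}\label{sec:local}

\begin{thm}\label{thm:local}
Let $K\subset\Sigma$ be a closed $G$-invariant set without isolated points. Then $\partial K\cap\cN\subset D$.
\end{thm}

Throughout this section we assume, for a contradiction, that some point $p\notin D$ belongs to $\partial K\cap\cN$. We fix a corresponding sequence $(\alpha_n,\beta_n)$.

\subsection{Charts and rails}
Let $\Delta_r\subset\C^2$ be the bidisk of radius $r$. Choose a holomorphic embedding $\Phi_0$ of a neighborhood of $\overline{\Delta_2}$ into $X(\C)\setminus D$, with $\Phi_0(0)=p$, such that
\begin{itemize}
\item $\Phi_0$ is real, i.e.\ it commutes with complex conjugation;
\item the invariant area pulls back to a constant multiple of $|dx\wedge dy|$;
\item $\alpha_n$ and $\beta_n$ converge uniformly to the identity near $\Phi_0(\overline{\Delta_2})$.
\end{itemize}
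A \textbf{chart} is a map $\Phi=\Phi_0\circ\Psi$, where $\Psi\colon\Delta_2\to\Delta_2$ is a real holomorphic embedding which is $1$-Lipschitz and has constant Jacobian. Its \textbf{size} $\sigma(\Phi)$ is the infimum of $\dist(\Phi(z),\Phi(z'))/|z-z'|$ over real points $z\neq z'$.

We read $K$ and the elements of $G$ in charts, so that $K$ becomes a subset of $\R^2$. An element $g$ is \textbf{$\delta$-small} in a chart if $g$ and $g\inv$ are $\delta$-close to the identity on $\Delta_1$. Its Jacobian is then $1$. All the statements below hold for $\delta$ and $\e$ below a fixed threshold, with constants that do not depend on the chart or on the elements.

\begin{defi}
A \textbf{rail of step $\e$} is a chart $\Phi$ together with two non-commuting elements $g,h\in G$ such that, with $\tau=\exp(-\e^{-4/5})$,
\begin{enumerate}
\item[(R1)] $|g(x,y)-(x+\e,y)|\leq\tau$ on $\Delta_1$, and $h$ is $2\e$-small;
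\item[(R2)] $K$ contains the origin, and $K\cap\Delta_1\subset\set{y\leq\tau}$.
\end{enumerate}
\end{defi}

To construct rails we use Neishtadt's theorem \cite{neishtadt}, in the form given in \cite[Thm 5.1]{gelfreich-vieiro}. \emph{If a real holomorphic symplectic map $g$ is $O(\e)$-close to the identity on $\Delta_{100}$, there is a real holomorphic Hamiltonian vector field on $\Delta_{50}$ which equals $g-\id+O(\e^2)$, and whose time one map is $O(e^{-c/\e})$-close to $g$ on $\Delta_{40}$.}

\begin{lem}\label{lem:rail}
Let $g$ and $h$ be non-commuting and $\delta$-small in a chart $\Phi$. Assume that $z\in K\cap\Delta_{1/2}$ lies on the boundary of an open disk of $\R^2$, of radius $\sqrt\delta$, which is disjoint from $K$. Then $g$ and $h$, in some order, belong to a rail of step $\sqrt\delta$. Moreover, if
\[ s(z):=\max(|g(z)-z|,|h(z)-z|) \]
is positive, the chart of this rail can be chosen of size at least $s(z)\sigma(\Phi)$.
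\end{lem}

\begin{proof}
Set $\e=\sqrt\delta$. We first reduce to the case where $s(z)>0$ and $z$ lies on the boundary of a disk of radius $s(z)/\e$ disjoint from $K$. This is clear if $s(z)>0$, because $s(z)\leq\delta$.

Suppose that $s(z)=0$. Since $z$ is not isolated in $K$, there are arbitrarily small $r$ such that the circle of center $z$ and radius $r$ meets $K$. Some disk of radius $r/10$ centered on this circle avoids $K$. Slide it along the circle until it touches $K$, at a point $z'$. For small $r$ we have $s(z')>0$, by Lemma~\ref{lem:fixed}(1). Also $s(z')\leq C\delta r\leq\e r/10$. We replace $z$ by $z'$.

Exchanging $g$ and $h$, we may assume that $s(z)=|g(z)-z|$. Take $z$ as the origin, rescale by $s(z)/\e$, and rotate. Since $Dg$ and $Dh$ are $O(\e^2)$-close to the identity, we get, on $\Delta_{100}$,
\[ g-\id=(\e,0)+O(\e^2),\qquad |h-\id|\leq\e+O(\e^2). \]
A disk of radius $1$ touches $K$ at the origin. It contains neither $g(0)$ nor $g\inv(0)$, so its center is $(0,\pm1)+O(\e)$. Changing $y$ into $-y$ if necessary, we assume that the sign is $+$.

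Apply Neishtadt's theorem, and straighten the Hamiltonian field to $\e\partial_x$, using time and energy as coordinates. This change of coordinates is real and symplectic, fixes the origin, and is $O(\e)$-close to the identity on $\Delta_{10}$. Now $g$ is $O(e^{-c/\e})$-close to the translation by $(\e,0)$, and $h^{\pm1}$ is $2\e$-close to the identity. Moreover, $K$ avoids the rectangle $\set{|x|\leq2\e,\ 1/10\leq y\leq3/2}$.

Let $(x_0,y_0)$ be a highest point of $K\cap\set{|x|\leq2\e,\ 0\leq y\leq3/2}$, so that $y_0<1/10$. Suppose that $(x,y)\in K$ satisfies $|x-x_0|<1$ and $y_0+\tau<y<y_0+1$. Then $O(1/\e)$ iterations of $g^{\pm1}$ bring this point into the strip $|x|\leq2\e$, and change its height by $O(e^{-c/\e}/\e)<\tau$. This contradicts the choice of $(x_0,y_0)$. So, taking $(x_0,y_0)$ as the new origin, we get a rail. The new coordinates multiply the size by at least $s(z)/2\e\geq s(z)$.
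\end{proof}

\subsection{Thin coordinates}
Let $(\Phi,g,h)$ be a rail of step $\e$. Write $h(x,0)=(\bar h(x),v(x))$ and $\eta=\exp(-\e^{-3/4})$. The \textbf{thin coordinates} are those given by $(x,y)\mapsto\Phi(x,\eta y)$.

\begin{lem}\label{lem:thin}
In thin coordinates we have, on $\Delta_{1/3}$,
\[ g(x,y)=(x+\e,y)+O(\eta),\qquad h(x,y)=\big(\bar h(x),\,y/\bar h'(x)\big)+O(\eta). \]
Moreover $K\cap\Delta_{1/3}\subset\set{y\leq\eta}$, and $K$ contains a point $O(\eta)$-close to $(i\e,0)$ for each integer $i$ with $|i\e|\leq1/4$.
\end{lem}

\begin{proof}
We work in the chart $\Phi$ and write $h=(h_1,h_2)$. The points $z_i=g^i(0)=(i\e,0)+O(\tau/\e)$ belong to $K$. Since $\tau/\e\ll\eta^2$, only the assertion on $h$ needs a proof.

As $h(z_i)\in K$, (R2) gives $v(i\e)\leq C\tau/\e$. Write $h\inv(z_i)=(x_i,y_i)$. This point is in $K$, so $y_i\leq\tau$. Since $0<\partial_yh_2\leq2$, we get
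\[ v(x_i)\geq h_2(x_i,y_i)-2\tau\geq-C\tau/\e. \]
By the intermediate value theorem, $|v|\leq C\tau/\e$ at some point between $i\e$ and $x_i$, hence within $3\e$ of $i\e$.

Let $n=\lfloor c\e^{-4/5}\rfloor$, with $c$ small. For $1\leq k\leq n$, choose such a point within $4\e$ of $k/(100n)$. The function $v$ is holomorphic and bounded by $1$ on the unit disk. Lagrange interpolation at these $n$ nodes, with Hermite's formula for the remainder, gives
\[ |v|\leq C^n\tau/\e+C(2/3)^n\leq\eta^2\qquad\text{on }\set{|x|\leq1/2}. \]
So $v'=O(\eta^2)$ on $\set{|x|\leq1/3}$. Since $h$ has Jacobian $1$, it follows that $\partial_yh_2(x,0)=1/\bar h'(x)+O(\eta^2)$ there. Now substitute $\eta y$ for $y$ and use Taylor's formula.
\end{proof}

\subsection{Small elements slide along rails}

\begin{pro}\label{pro:slide}
For every rail of step $\e$, we have $|\bar h'(x)-1|\leq\exp(-\e^{-1/10})$ on the complex disk $\set{|x|\leq1/10}$.
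\end{pro}

\begin{proof}
Set $u=\bar h'-1$ and $N=\e^{-1/10}$, and suppose that $|u|>e^{-N}$ somewhere on that disk. We shall construct an arc that contradicts Lemma~\ref{lem:arc}. Until Step 2, the symbols $o(\cdot)$ refer to $\e\to0$. After that, $\e$ is fixed and small enough.

\step{1}A window in which the dynamics is hyperbolic.

We have $u=O(\e)$ on $\set{|x|\leq9/10}$. By Jensen's formula, $u$ has $O(N)$ zeros in $\set{|x|<1/2}$. Divide $u$ by the Blaschke product of these zeros. By Harnack's inequality, the logarithm of the modulus of the quotient and its logarithmic derivative are $O(N)$ on $\set{|x|\leq1/4}$. Choose $x_*\in[-1/10,1/10]$ at distance at least $c/N$ from the zeros, and set $r=N^{-3}$. Then
\[ \kappa:=|u(x_*)|\geq e^{-N^2},\qquad u'/u=O(N^2)\ \text{ on }\set{|x-x_*|\leq20r}. \]
On this disk, $u=u(x_*)+o(\kappa)$ and $ru'=o(\kappa)$. Note also that $\kappa=O(\e)$, $\eta/r=o(\kappa)$, and $\e_1:=\e/r=o(1)$.

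Starting from the thin coordinates, take $(x_*,0)$ as the origin and rescale both coordinates by $r$. Let $F=h$ if $u(x_*)>0$, and $F=h\inv$ otherwise. Set $F_\pm=g^{\pm3}F$. By Lemma~\ref{lem:thin}, the following holds on $\Delta_{10}$.
\begin{enumerate}
\item[(a)] $DF_\pm=\left(\begin{smallmatrix}1+\kappa&0\\0&1-\kappa\end{smallmatrix}\right)+o(\kappa)$, and $F_\pm$ maps $\set{y=0}$ into $\set{|y|\leq o(\kappa)}$.
\item[(b)] $F_+$ moves real points to the right and $F_-$ moves them to the left, by an amount between $\e_1/2$ and $6\e_1$.
\item[(c)] $K\subset\set{y\leq o(\kappa)}$, and $K$ contains a point at distance $o(1)$ from the origin.
\end{enumerate}
Let $R$ be the real rectangle $\set{|x|\leq1,\ |y|\leq1/100}$. For $z=(x,y)\in R$, set $F_z=F_-$ if $x\geq0$, and $F_z=F_+$ otherwise. By (a) and (b), the map $z\mapsto z^+=F_z(z)$ sends $R$ into itself, and its periodic points lie in the interior of $R$.

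\step{2}Visible points.

Let $z=(x,y)\in K\cap R$ and $1\leq\rho\leq2$. A \emph{roof} of radius $\rho$ at $z$ is a real holomorphic function $\psi$ on $\set{|\xi-x|<\rho}$ such that $\psi(x)=y$, $|\psi'|\leq1/10$, and no point of $K\cap\Delta_{10}$ lies strictly above the real graph of $\psi$. The point $z$ is \emph{visible} if it has a roof.

Visible points exist. Indeed, by (c), the maximum of $y-x^2/100$ on $K\cap\set{|x|\leq4,\ |y|\leq1}$ is attained near the origin, and the corresponding parabola is a roof.

If $\psi$ is a roof of radius $\rho$ at $z$, then $F_z$ transforms it into a roof $\psi^+$ of radius $\min(2,(1+\kappa/2)\rho)$ at $z^+$. To see this, note that the first coordinate of $F_z(\xi,\psi(\xi))$ has derivative $1+\kappa+o(\kappa)$. So the image of the graph contains a graph over the required disk, and its slope is at most $1/10$ by (a). The part of the graph of $\psi$ that we use stays at horizontal distance at least $\kappa/5$ from the boundary.

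Now suppose that a point of $K$ lies strictly above the graph of $\psi^+$. Join it to this graph by a vertical segment, which has length at most $1$ by (c). The preimage of the segment starts on the graph of $\psi$ and is tangent to vectors $(o(\kappa),1+o(1))$. So it ends at a point of $K$ strictly above the graph of $\psi$, which is impossible. The same computation shows that $F_z$ does not increase vertical distances to the roof.

\step{3}For infinitely many $n$, one of $\alpha_n$, $\beta_n$ moves a visible point.

Suppose not. Then, for large $n$, both $\alpha_n$ and $\beta_n$ fix all visible points. By Lemma~\ref{lem:fixed}(1) there are finitely many visible points, so one of them, say $z$, is periodic under $z\mapsto z^+$. Let $W\in G$ be the corresponding product of maps $F_\pm$. By (a), $z$ is a saddle fixed point of $W$, and roofs at $z$ are transverse to its stable direction.

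Iterate a roof under $W$ and extract a limit. We get a roof of radius $2$ which, by the inclination lemma, coincides near $z$ with $W^u_{\rm loc}(z)$. So every point of $K\cap W^u_{\rm loc}(z)$ close to $z$ is visible. If $K\cap W^u_{\rm loc}(z)$ contained a point other than $z$, the backward orbit of this point would provide infinitely many visible points. Hence $K\cap W^u_{\rm loc}(z)=\set z$.

It follows that, near $z$, the set $K$ is contained in $W^s_{\rm loc}(z)$. Otherwise, forward orbits of points of $K$ would accumulate on $W^u_{\rm loc}(z)\setminus\set z$. But $z$ is not isolated in $K$, and it is fixed by $\alpha_n$ and $\beta_n$. So the analytic arc $W^s_{\rm loc}(z)$ meets its images under $\alpha_n$ and $\beta_n$ in sequences converging to $z$. It therefore shares a subarc with each of them, which contradicts Lemma~\ref{lem:arc}.

\step{4}The set $K$ contains a piece of a roof.

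By Step 3, there are $k_n\in G$, visible points $z_n$, and numbers $\delta_n\to0$, such that $k_n^{\pm1}$ is $\delta_n$-close to the identity in $C^1(\Delta_5)$ and $w_n=k_n(z_n)-z_n$ is not zero. Consider the \emph{chain} of points
\[ k_n^i(z_n)\in K,\qquad |i|\leq m_n:=\lfloor\delta_n^{-1/2}\rfloor. \]
Its consecutive chords are $w_n+O(\delta_n^{1/2}|w_n|)$, and its diameter tends to $0$. Roofs have bounded curvature, and the two points $k_n^{\pm1}(z_n)=z_n\pm w_n+O(\delta_n|w_n|)$ lie on or below a roof at $z_n$. So $w_n$ is tangent to this roof up to an angle $O(\delta_n)$. For large $n$, all the chords thus have slope at most $1/5$, and their horizontal components have the same sign and ratios at most $2$.

Follow the orbit of $z_n$ under $z\mapsto z^+$, and apply the successive maps $F_z$ to the whole chain and to the roof. By (a), slopes remain at most $1/5$, and horizontal components are multiplied by $1+\kappa+o(\kappa)$. Let $d_j$ be the horizontal length of the chain at time $j$. We stop when $d_j$ first exceeds $1/4$, so that $\sum_jd_j\leq C/\kappa$.

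Each chord is transformed by the average of $DF_z$ along it. These averages differ from each other by $O(d_j)$, and each of them contracts differences of slopes by a factor at most $1-\kappa$. So the oscillation $\omega_j$ of the slopes satisfies $\omega_{j+1}\leq(1-\kappa)\omega_j+Cd_j$, whence $\sum_j\omega_j\leq C/\kappa^2$. At time $j$, the logarithm of the ratio of two horizontal components changes by $O(\omega_j+d_j)$. These ratios are therefore bounded independently of $n$.

The final chain is thus contained in $K$, has horizontal length between $1/4$ and $1/2$, and has chords of length $O(1/m_n)$. By Step 2, its vertical distance to the final roof tends to $0$. Letting $n\to\infty$ along a subsequence, we obtain a roof $\psi$ whose graph over some interval of length $1/4$ is contained in $K$. Call this arc $I$.

\step{5}Conclusion.

Let $k$ be $\alpha_n$ or $\beta_n$, with $n$ large, and let $z$ be in the middle third of $I$. The point $k(z)\in K$ is not above the roof. Suppose that it is strictly below, and let $z'\in I$ be the point vertically above it. Since $k\inv$ is $C^1$-close to the identity, the point $k\inv(z')\in K$ is strictly above the roof, which is impossible. So $k(z)\in I$. This contradicts Lemma~\ref{lem:arc}.
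\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
We construct a sequence of rails, and estimate their steps in two incompatible ways.

\step{1}A first rail.

In the chart $\Phi_0$, take a real point outside $K$ and close to the origin, and let $z$ be a nearest point of $K$. For any small $\delta$, Lemma~\ref{lem:rail} applies to $z$ and to $(\alpha_n,\beta_n)$ with $n$ large. This gives a rail whose step $\e_0$ is as small as we wish.

\step{2}From one rail to the next.

Let $(\Phi,g,h)$ be a rail of step $\e$ and size $\sigma$, with $g$ and $h$ of length at most $\ell$. Set $\theta=\exp(-\e^{-1/10})$. By Lemma~\ref{lem:thin} and Proposition~\ref{pro:slide}, in thin coordinates $g$ and $h$ are $O(\theta)$-close to translations of length $O(\e)$ on $\Delta_{1/10}$. So the commutators $g'$, $h'$ of \eqref{eq:comm} are $\theta^{1/2}$-small in the chart
\[ \Phi'(x,y)=\Phi(x/40,\eta y/40). \]
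They do not commute, and have length at most $4\ell$.

In this chart, $K\subset\set{y\leq40\eta}$, and $K$ has a point $O(\eta)$-close to $(40i\e,0)$ for $|i|\leq1/(160\e)$. For each such $i$, lower a disk of radius $\e$ along the vertical line $x=40i\e$, starting from height $1/4$, until it touches $K$ at a point $z_i\in\Delta_{1/2}$. As $\e\geq\theta^{1/4}$, Lemma~\ref{lem:rail} applies at any of the $z_i$. It gives a new rail, of step
\begin{equation}\label{eq:tower}
\e'=\theta^{1/4}=\exp\big(-\tfrac14\e^{-1/10}\big).
\end{equation}

\step{3}Control of the size.

Let $C_0$ and $T(\cdot)$ be given by Proposition~\ref{pro:loja} for $Y=\Phi_0(\overline{\Delta_2})$. Assume that
\begin{equation}\label{eq:many}
1/(100\e)\geq e^{4C_0\ell},
\end{equation}
and set $T=T(4\ell)$ and $\Lambda=\log(2/\sigma\e)$.

There are at least $1/(100\e)$ points $z_i$. In the chart $\Phi$ their abscissas differ by at least $\e/2$, so in $X$ they are at mutual distance at least $e^{-\Lambda}$. By Proposition~\ref{pro:loja}, $g'$ moves one of them by at least $e^{-T\Lambda}$. Since charts are uniformly Lipschitz, for this point we get
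\[ ce^{-T\Lambda}\leq s(z_i)\leq\theta^{1/2}, \]
where $s$ is computed for $g'$ and $h'$ in the chart $\Phi'$. In particular
\begin{equation}\label{eq:bound}
\e^{-1/10}\leq3T\Lambda.
\end{equation}
We construct the new rail at this point $z_i$. Its size $\sigma'$ is at least $s(z_i)\sigma\eta/40$. So $\Lambda'=\log(2/\sigma'\e')$ satisfies
\begin{equation}\label{eq:size}
\Lambda'\leq\Lambda+T\Lambda+\e^{-3/4}+\e^{-1/10}+C\leq(3T\Lambda)^8,
\end{equation}
where the last inequality follows from \eqref{eq:bound}.

\step{4}Conclusion.

Iterating Step 2, we obtain rails of steps $\e_j$ whose elements have length at most $\ell_j=4^j\ell_0$. By \eqref{eq:tower}, the numbers $t_j=\e_j^{-1/20}$ satisfy $t_{j+1}\geq\exp(t_j)$. So $1/\e_j$ is at least a tower of $j$ exponentials. In particular \eqref{eq:many} holds for all large $j$, and from then on we choose the rails as in Step 3.

Now $\log T(4\ell_j)=\exp(4^{j+1}C_0\ell_0)$. So \eqref{eq:size} gives $\log\Lambda_j\leq\exp(\exp(C'j))$ for some $C'$ and all large $j$. By \eqref{eq:bound},
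\[ 1/\e_j\leq\exp(\exp(\exp(C''j))) \]
for some $C''$ and all large $j$. This contradicts the previous lower bound, and Theorem~\ref{thm:local} is proved. \qed

\section{Proof of the main theorem}\label{sec:conclusion}

\subsection{Stationary measures}
A measure is \textbf{Zariski diffuse} if it gives no mass to proper algebraic subsets. By the maximum principle, the atoms of a stationary measure lie on finite orbits. An ergodic stationary measure which is not Zariski diffuse is carried by a finite orbit or by $D$ (see \cite[Prop. 10.6]{stiffness}).

A hyperbolic ergodic stationary measure has an Oseledets stable direction $E^s_\omega(y)$. It is \textbf{non-random} if it does not depend on $\omega$; it is then a $G$-invariant line field. We use the following three results.
\begin{enumerate}
\item[(S1)] A Zariski diffuse, hyperbolic, ergodic $\nu$-stationary measure whose stable direction is non-random is $G$-invariant (Cantat and Dujardin \cite[Thms C and 9.1]{stiffness}; see \cite[\S 1.4]{survey}).
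\item[(S2)] A hyperbolic ergodic $\nu$-stationary measure on $\Sigma$ has finite support, or has a non-random stable direction, or is the normalized restriction of the area to a set of positive measure (Brown and Rodriguez Hertz \cite[Thm 3.4]{br}).
\item[(S3)] For a smooth action of $G$ on a closed manifold, an ergodic $\nu$-stationary measure without negative exponent is invariant (Crauel \cite{crauel}; see \cite{avila-viana}).
\end{enumerate}

\begin{lem}\label{lem:line}
Let $\mu$ be an ergodic $G$-invariant measure on $\Sigma$ which lifts to a $G$-invariant probability measure $\hat\mu$ on $\P(TX)$. Then $\mu$ is not hyperbolic. Consequently, the stable direction of a hyperbolic ergodic stationary measure which is finitely supported or Zariski diffuse is never non-random.
\end{lem}

\begin{proof}
We may assume that $\hat\mu$ is ergodic. The map $w\mapsto\int\log(\|Dw\cdot v\|/\|v\|)\,d\hat\mu$ is a homomorphism $G\to\R$. Its average with respect to $\nu$ is a Lyapunov exponent of $\mu$, and it vanishes because $\nu$ is symmetric. The second assertion follows from the first one and from (S1).
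\end{proof}

\subsection{Orbits of the Schottky subgroup}

\begin{pro}\label{pro:G}
Let $x\in\Sigma\setminus D$ have an infinite $G$-orbit. Then $K=\overline{G\cdot x}$ contains the component of $\Sigma\setminus D$ in which $x$ lies.
\end{pro}

\begin{proof}
We claim that \emph{$\partial V\setminus D$ is finite for every component $V$ of $\Sigma\setminus K$}.

Let us first deduce the proposition. Let $U$ be a component of $\Sigma\setminus D$ which is not contained in $K$, and let $V$ be a component of $\Sigma\setminus K$ that meets $U$. By the claim, $U\setminus\partial V$ is connected, so it is contained in $V$. Thus $K\cap U$ is finite. Since $\Sigma\setminus D$ has finitely many components and $G\cdot x$ is infinite, some point of $G\cdot x$ lies in a component contained in $K$. By invariance, so does $x$.

Suppose now that the claim fails for some $V$. As $G$ preserves the area, the orbit of $V$ consists of finitely many components $V_1,\dots,V_q$. The set $L=\bigcup_i\partial V_i\setminus D$ is infinite, $G$-invariant, and contained in $\partial K$. Let $L'$ be the set of its accumulation points. It is non-empty, compact and $G$-invariant.

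\step{1}Every ergodic stationary measure on $L'$ is hyperbolic.

By Proposition~\ref{pro:pigeon}, it suffices to show that $L'\cap\cN=\emptyset$. Suppose that $y\in L'\cap\cN$, and let $(\alpha_n,\beta_n)$ converge to the identity on a neighborhood $B$ of $y$. Note that $B$ contains infinitely many points of $G\cdot x$.

If $K$ had an isolated point, all the points of $G\cdot x$ would be isolated in $K$. Then, for large $n$, $\alpha_n$ would fix any prescribed finite subset of $B\cap G\cdot x$. This contradicts Lemma~\ref{lem:fixed}(2), applied to a field of definition of $X$, $G$ and $x$. So $K$ has no isolated point. But $\cN$ is open, so it contains a point of $L\subset\partial K\setminus D$. This contradicts Theorem~\ref{thm:local}.

\step{2}Algebraic subsets are repelling.

Let $Z$ be either $D$ or a finite orbit contained in $L'$. Let $P$ be the Markov operator of $\nu$. Following Eskin and Margulis \cite{eskin-margulis} (see also \cite{chung,hyperbolic}), we show that there are $n_0$, $s>0$, $c_1<1$ and $c_2$ such that
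\begin{equation}\label{eq:margulis}
P^{n_0}\varphi\leq c_1\varphi+c_2\ \text{ on }L\setminus Z,\qquad\text{where }\varphi=\dist(\cdot,Z)^{-s}.
\end{equation}

Assume first that $Z$ is a finite orbit. Let $\hat\mu$ be an ergodic stationary measure on $\P(T\Sigma)$ above $Z$. By Step 1, its exponent is not zero. If it were negative, $\hat\mu$-almost every line would equal $E^s_\omega$ for almost every $\omega$, contradicting Lemma~\ref{lem:line}. So it is positive.

Assume now that $Z=D$. By Step 1 and Lemma~\ref{lem:line}, applied to the tangent lines of the branches of $D$, the set $L'\cap D$ contains no finite orbit. So it avoids the singular points of $D$. Let $\mu$ be an ergodic stationary measure on $L'\cap D$. If its exponent along $D$ were non-negative, then $\mu$ would be invariant, by (S3) applied to the real locus of the normalization of $D$. This contradicts Step 1 and Lemma~\ref{lem:line}. So the exponent of $\mu$ in the normal direction to $D$ is positive.

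In both cases, consider the compact space of real normal directions to $Z$ at the points of $L'\cap Z$. We have shown that all its stationary measures have a positive exponent. Any limit of Ces\`aro averages of the random walk, with varying starting points, is stationary. Hence, for some $n_0$, the average of the logarithm of the normal expansion with respect to $\nu^{*n_0}$ is bounded below by a positive constant on this space. For small $s>0$, the average of the $(-s)$-th power of the expansion is then uniformly less than $1$. This gives $P^{n_0}\varphi\leq c_1\varphi$ near $L'\cap Z$. On the rest of $L\setminus Z$ the function $P^{n_0}\varphi$ is bounded, and \eqref{eq:margulis} follows.

\step{3}The set $L'$ carries a Zariski diffuse stationary measure.

If $L$ contains a point $z$ with infinite orbit, set $\mu_n=\frac1n\sum_{j<n}\nu^{*j}*\delta_z$. Otherwise, let $\mu_n$ be the uniform measures on a sequence of distinct finite orbits in $L$. Let $\mu_\infty$ be a cluster value of $(\mu_n)$. It is stationary. It gives no mass to isolated points of $L$: this is clear in the second case, and in the first one an atom cannot lie on $G\cdot z$. So $\mu_\infty$ is carried by $L'$.

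For each $Z$ as in Step 2, \eqref{eq:margulis} shows that $\int\varphi\,d\mu_n$ is bounded for large $n$. So $\mu_\infty(Z)=0$. By Lemma~\ref{lem:fixed}(1), there are only countably many finite orbits outside $D$. Hence almost every ergodic component of $\mu_\infty$ is Zariski diffuse. Let $\mu$ be such a component, carried by $L'$.

\step{4}Conclusion.

By Step 1, Lemma~\ref{lem:line} and (S2), $\mu$ is the normalized restriction of the area to a set of positive measure. So $\nu^\Z\times\mu$ is invariant under the two-sided skew product. Its conditional measures along stable and unstable manifolds are absolutely continuous, with positive densities (see \cite[Cor. 6.1.4]{ledrappier-young}, and \cite{liu-qian} for random maps). Hence, for almost every $(\omega,y)$, both $W^s_{\omega,\rm loc}(y)$ and $W^u_{\omega,\rm loc}(y)$ are contained in $\supp(\mu)\subset K$.

Fix a typical $\omega$, and a Pesin block of such points $y$, with positive area and small diameter. The local stable manifolds of its points form a continuous family of graphs, any two of which are disjoint or equal. The same holds for the unstable manifolds, and the two families cross each other. In each family, all but countably many leaves are accumulated from both sides by other leaves. So some point $y\in\supp(\mu)$ lies in the interior of arbitrarily small curvilinear rectangles whose sides are contained in $K$.

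Each $V_i$ is connected and disjoint from $K$. If the rectangle is small enough, it cannot contain $V_i$, so it is disjoint from $V_i$. This contradicts $y\in L'\subset\bigcup_i\partial V_i$, and proves the claim.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\Gamma\cdot x$ is infinite. By Condition (F), this orbit is contained in $X(\bfk)\setminus D$ for some finitely generated field $\bfk$. By Lemma~\ref{lem:fixed}(2), one of its points, say $\gamma(x)$, has an infinite $G$-orbit. By Proposition~\ref{pro:G}, $\overline{\Gamma\cdot x}$ contains $\gamma(U)$. So it contains $\overline{\Gamma\cdot U}$. The other inclusion is clear.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:closed} and~\ref{cor:mazur}]
A point of $U$ with finite orbit is fixed by a power of $a$. By Lemma~\ref{lem:fixed}(1), such points form a countable set. So the first assertion of Corollary~\ref{cor:closed} follows from Theorem~\ref{thm:main}. The second one follows too, since a non-empty open subset of a perfect compact set is uncountable.

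For Corollary~\ref{cor:mazur}, assume that $X(\bfk)\cap U$ is infinite. By Lemma~\ref{lem:fixed}(2), it contains a point with infinite orbit. This orbit is contained in $X(\bfk)$, and its closure contains $U$.
\end{proof}

Sections~\ref{sec:schottky} and~\ref{sec:exponents} adapt to complex points without change. Section~\ref{sec:local} does not: it uses the fact that a flow line separates the real plane. This leaves the following question.

\begin{que}
Let $\Gamma$ be a non-elementary group of automorphisms of a complex K3 surface $X$. Is the closure of every infinite orbit outside $D_\Gamma$ equal to $X(\C)$ or to a totally real analytic surface?
\end{que}

\begin{thebibliography}{99}

\bibitem{avila-viana} A. Avila and M. Viana. Extremal Lyapunov exponents: an invariance principle and applications. \emph{Invent. Math.} 181, 2010.

\bibitem{benard-zhang} T. B\'enard and Z. Zhang. Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime. arXiv:2605.27008.

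\bibitem{benoist-quint} Y. Benoist and J.-F. Quint. Mesures stationnaires et ferm\'es invariants des espaces homog\`enes. \emph{Ann. of Math.} 174, 2011.

\bibitem{befr} A. Brown, A. Eskin, S. Filip, and F. Rodriguez Hertz. Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method. Preprint, 2025.

\bibitem{br} A. Brown and F. Rodriguez Hertz. Measure rigidity for random dynamics on surfaces and related skew products. \emph{J. Amer. Math. Soc.} 30, 2017.

\bibitem{cantat} S. Cantat. Dynamics of automorphisms of compact complex surfaces. In \emph{Frontiers in complex dynamics}. Princeton Univ. Press, 2014.

\bibitem{stiffness} S. Cantat and R. Dujardin. Random dynamics on real and complex projective surfaces. \emph{J. Reine Angew. Math.} 802, 2023.

\bibitem{finite} S. Cantat and R. Dujardin. Finite orbits for large groups of automorphisms of projective surfaces. arXiv:2012.01762.

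\bibitem{invariant} S. Cantat and R. Dujardin. Invariant measures for large automorphism groups of projective surfaces. arXiv:2110.04213.

\bibitem{hyperbolic} S. Cantat and R. Dujardin. Hyperbolicity for large automorphism groups of projective surfaces. arXiv:2211.02418.

\bibitem{survey} S. Cantat and R. Dujardin. Dynamics of automorphism groups of projective surfaces: classification, examples and outlook. arXiv:2310.01303.

\bibitem{chung} P. N. Chung. Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces. Preprint, 2020.

\bibitem{crauel} H. Crauel. Non-Markovian invariant measures are hyperbolic. \emph{Stochastic Process. Appl.} 45, 1993.

\bibitem{eskin-margulis} A. Eskin and G. Margulis. Recurrence properties of random walks on finite volume homogeneous manifolds. In \emph{Random walks and geometry}. de Gruyter, 2004.

\bibitem{filip-tosatti} S. Filip and V. Tosatti. Gaps in the support of canonical currents on projective K3 surfaces. \emph{J. Geom. Anal.} 34, 2024.

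\bibitem{gelfreich-vieiro} V. Gelfreich and A. Vieiro. Nekhoroshev theory and discrete averaging. arXiv:2411.02190.

\bibitem{ghys} \'E. Ghys. Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e. \emph{Bol. Soc. Brasil. Mat.} 24, 1993.

\bibitem{guivarch-starkov} Y. Guivarc'h and A. N. Starkov. Orbits of linear group actions, random walks on homogeneous spaces and toral automorphisms. \emph{Ergodic Theory Dynam. Systems} 24, 2004.

\bibitem{jpt} G. Jeronimo, D. Perrucci, and E. Tsigaridas. On the minimum of a polynomial function on a basic closed semialgebraic set and applications. \emph{SIAM J. Optim.} 23, 2013. arXiv:1112.0544.

\bibitem{kawaguchi} S. Kawaguchi. Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint. \emph{Amer. J. Math.} 130, 2008.

\bibitem{lazarsfeld} R. Lazarsfeld. \emph{Positivity in algebraic geometry I}. Springer, 2004.

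\bibitem{ledrappier-young} F. Ledrappier and L.-S. Young. The metric entropy of diffeomorphisms I. \emph{Ann. of Math.} 122, 1985.

\bibitem{liu-qian} P.-D. Liu and M. Qian. \emph{Smooth ergodic theory of random dynamical systems}. Lecture Notes in Math. 1606. Springer, 1995.

\bibitem{loray-rebelo} F. Loray and J. Rebelo. Minimal, rigid foliations by curves on $\mathbb{CP}^n$. \emph{J. Eur. Math. Soc.} 5, 2003.

\bibitem{mazur} B. Mazur. The topology of rational points. \emph{Experiment. Math.} 1, 1992.

\bibitem{milnor} J. Milnor. On the Betti numbers of real varieties. \emph{Proc. Amer. Math. Soc.} 15, 1964.

\bibitem{moriwaki} A. Moriwaki. Arithmetic height functions over finitely generated fields. \emph{Invent. Math.} 140, 2000.

\bibitem{muchnik} R. Muchnik. Semigroup actions on $\mathbb T^n$. \emph{Geom. Dedicata} 110, 2005.

\bibitem{nakai} I. Nakai. Separatrices for non solvable dynamics on $\C,0$. \emph{Ann. Inst. Fourier} 44, 1994.

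\bibitem{namikawa} Y. Namikawa. Periods of Enriques surfaces. \emph{Math. Ann.} 270, 1985.

\bibitem{neishtadt} A. I. Neishtadt. The separation of motions in systems with rapidly rotating phase. \emph{J. Appl. Math. Mech.} 48, 1984.

\bibitem{rebelo-reis} J. Rebelo and H. Reis. Discrete orbits, recurrence and solvable subgroups of $\mathrm{Diff}(\C^2,0)$. arXiv:1406.0461.

\bibitem{rebelo-roeder} J. Rebelo and R. Roeder. Dynamics of groups of automorphisms of character varieties and Fatou/Julia decomposition for Painlev\'e 6. arXiv:2104.09256.

\bibitem{roda} M. Roda. Classifying hyperbolic ergodic stationary measures on compact complex surfaces with large automorphism groups. arXiv:2410.18350.

\bibitem{silverman} J. H. Silverman. Rational points on K3 surfaces: a new canonical height. \emph{Invent. Math.} 105, 1991.

\bibitem{sterk} H. Sterk. Finiteness results for algebraic K3 surfaces. \emph{Math. Z.} 189, 1985.

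\end{thebibliography}

\end{document}
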